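# Weingarten curvature does not determine a convex hypersurface: the sharp uniqueness range for the $L_p$ curvature problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $n\ge3$ and $1\le k\le n-1$ we construct two non-congruent, real-analytic, strictly convex closed hypersurfaces in $\mathbb R^{n+1}$ whose $k$-th Weingarten curvatures agree at points with the same normal. This answers the Alexandrov–Chern uniqueness problem negatively in every case not covered by the theorems of Minkowski and Alexandrov. More generally, for $n\geq 3$ we determine all real $p$ for which even solutions of the $L_p$ curvature problem, closed or capillary, are unique. The range is $p\ge k+1$ if $k\le n-2$, and $p\ge (n+1)/2$ if $k=n-1$.

## 1. Introduction

Let $\Sigma\subset\mathbb R^{n+1}$ be a closed hypersurface that is strictly convex, meaning that its principal curvatures $\kappa$ are positive. Let $S_k=\sigma_k(\kappa)$ be their $k$-th elementary symmetric function.

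*Does $S_k$, as a function of the outer normal, determine $\Sigma$ up to translation?*

This problem goes back to Alexandrov [1] and Chern [3]; see [6]. The answer is yes for $k=n$, by Minkowski's theorem. It is also yes for $n=2$, by Alexandrov's theorem [1, 8].

The problem is the case $p=1$ of the $L_p$ curvature problem, which we formulate for closed and capillary hypersurfaces together. Let $M$ be either $\mathbb S^n$ or the cap $\mathbb S^n_\theta=\{x\in\mathbb S^n:x_{n+1}\ge\cos\theta\}$, with round metric $g$ and outer conormal $\mu$. Put
$$\tau[h]=\nabla^2h+hg,\qquad \mathcal Bh=\partial_\mu h-\cot\theta\,h\quad\text{on }\partial M .$$
Boundary conditions are void when $M=\mathbb S^n$. A function is *even* if it is invariant under $\iota$, where $\iota x=-x$ on $\mathbb S^n$ and $\iota(x',x_{n+1})=(-x',x_{n+1})$ on a cap. Let
$$\mathcal S=\{h\in C^\infty(M):\ h\text{ even},\ h>0,\ \tau[h]>0,\ \mathcal Bh=0\}.$$
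These are the support functions of even, strictly convex hypersurfaces that are closed, or capillary with contact angle $\theta$. The eigenvalues of $\tau[h]$ are the principal radii. The $L_p$ curvature problem is
$$\phi\,h^{p-1}\,\sigma_k\big(\tau[h]^{-1}\big)=1,\qquad h\in\mathcal S,\tag{1}$$
where $\phi$ is smooth, positive and even.

### Previous results

Let $k\le n-1$. Existence is known for all $p\ge1$, with an eigenvalue formulation at $p=k+1$. In the closed case it is due to Guan–Guan [6] for $p=1$, Hu–Ivaki [11] for $1<p<k+1$, Lee [15] for $p=k+1$, and Guan–Ren–Wang [7] for $p>k+1$. For caps with $\theta<\pi/2$ it is due to Mei–Wang–Weng (see [17]) and Hu–Ivaki [12].

Uniqueness is known for $p\ge k+1$, up to dilation at $p=k+1$ [15, 16, 17]. Below $k+1$ it is known when one prescribes symmetric functions of the *radii* instead. Examples are the Alexandrov–Fenchel–Jessen theorem [20], its $L_p$ versions [9, 17], and its recent extension [2]. Those proofs use mixed volume inequalities, which do not apply to (1). To my knowledge, for $n\ge3$, $k\le n-1$ and general $\phi$, uniqueness in (1) had been neither proved nor disproved for any $p\in[1,k+1)$.

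### New results

**Theorem 1.** *Let $n\ge3$ and $1\le k\le n-1$. There are two origin-symmetric, real-analytic, strictly convex closed hypersurfaces in $\mathbb R^{n+1}$ that have the same $S_k$ at points with the same outer normal, but different mean widths. They can be chosen arbitrarily close to the unit sphere in the Hausdorff distance.*

In particular, neither the mean curvature nor the scalar curvature determines a convex hypersurface in $\mathbb R^4$.

**Theorem 2.** *Let $n\ge3$, $1\le k\le n-1$ and $p\in\mathbb R$. Let $M=\mathbb S^n$, or $M=\mathbb S^n_\theta$ with $0<\theta<\pi/2$. Put*
$$p_*=\begin{cases}k+1,&k\le n-2,\\ (n+1)/2,&k=n-1.\end{cases}$$

*(a) If $p<p_*$, then (1) has two distinct solutions for some $\phi$.*

*(b) If $p\ge p_*$, then (1) has at most one solution for every $\phi$ (up to dilation if $p=k+1$).*

*Moreover, (a) holds for all $\theta\in(0,\pi)$, and (b) also holds for $n=2$, $k=1$.*

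Part (a) is new, as is part (b) for $(n+1)/2\le p<n$. For $n=2$ the range $1<p<3/2$ is not decided here.

### Method

In Sections 2 and 3 we add fine corrugations to a convex body. They turn a given function, after a small change, into a strict supersolution of the linearized equation. Different corrugations turn it into a strict subsolution. In Section 4 the unknown itself selects, point by point, which corrugations are used. A fixed point argument then gives two exact solutions. Section 5 constructs the starting function, and Section 6 proves uniqueness.

Lamination hulls and corrugations come from convex integration [5, 19]. The starting functions are modelled on $(|y|^2-|z|^2)/\sqrt{|y|^2+|z|^2}$, a component of the Lawson–Osserman map [14]. That function shows that the linear rigidity behind Alexandrov's theorem fails in $\mathbb R^4$; see [10].

### Notation

For a positive definite matrix $A$ of size at least $k$, set
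$$G(A)=-\log\sigma_k(A^{-1}),\qquad L_A(W)=\tfrac{d}{dt}\big|_{t=0}G(A+tW).$$
The linear form $L_A$ has a positive definite coefficient matrix, and $L_A(A)=k$. Equation (1) reads
$$\mathcal G(h):=G(\tau[h])-(p-1)\log h=\log\phi.$$

Put $q=(p-1)/k$. A *pair* $(u,w)$ consists of smooth even functions with $u>0$ and $\tau[u]>0$. No boundary condition is imposed on a pair. Define
$$J(u,w)=(A,W)=\Big(\tau[u],\ \tau[w]-q\frac wu\,\tau[u]\Big).$$
The linearization of $\mathcal G$ at $u$ is then
$$\mathcal L_uw=L_A(\tau[w])-(p-1)\frac wu=L_A(W).$$

## 2. A lamination hull

Consider pairs $J=(A,W)$ of symmetric $d\times d$ matrices with $A>0$, normed by the larger of the two operator norms. Write $(a,b)\xi^2=(a\,\xi\otimes\xi,\ b\,\xi\otimes\xi)$.

For a set $\mathcal R$ of such pairs, let $\mathcal R'\supset\mathcal R$ be the union of all segments $[J_1,J_2]$ with $J_1,J_2\in\mathcal R$ and $J_1-J_2$ of the form $(a,b)\xi^2$. Define
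$$\mathcal R_0=\{(A,W):L_A(W)<0\},\qquad \mathcal R_{j+1}=\mathcal R_j',\qquad \mathcal R_\infty=\bigcup_j\mathcal R_j .$$
Each of these sets is open, $O(d)$-invariant, and stable under decreasing $W$. Also $\mathcal R_\infty'=\mathcal R_\infty$.

**Lemma 3.** *Let $d\ge k+1$, and let $(A_0,W_0)$ be the restriction of the forms $(A,W)$ to a hyperplane $\Pi$. If $(A_0,W_0)\in\mathcal R_j$ in dimension $d-1$, then $(A,W)\in\mathcal R_{j+1}$.*

*Proof.* First let $j=0$. We may take $\Pi=e_d^\perp$. Write
$$A=\begin{pmatrix}A_0&v\\v^T&A_{dd}\end{pmatrix},\qquad \alpha=A_{dd}-v^TA_0^{-1}v>0,\qquad z=(-A_0^{-1}v,1).$$
Then $A^{-1}=(A_0^{-1}\oplus0)+\alpha^{-1}z\otimes z$. Since $\sigma_k$ is affine in rank-one directions,
$$\sigma_k(A^{-1})=S+P/\alpha,\qquad S=\sigma_k(A_0^{-1}),$$
where $P>0$ is a smooth function of $(A_0,v)$ alone.

Let a dot denote the derivative in the direction $W$. The hypothesis says that $\dot S>0$. For $a>-\alpha$, the pair $(A,W)+(a,b)e_d^2$ lies in $\mathcal R_0$ exactly when
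$$b<\psi(a):=\frac{\dot S(\alpha+a)^2+\dot P(\alpha+a)}{P}-\dot\alpha .$$
The quadratic $\psi$ has positive leading coefficient. So for large $T$, its chord over $[-\alpha/2,T]$ is positive at $a=0$. Lowering this chord gives a segment through $(0,0)$ with both ends in $\{b<\psi(a)\}$. Thus $(A,W)\in\mathcal R_1$.

Now let $j\ge1$. Write $(A_0,W_0)$ as a convex combination of two pairs $(A_0,W_0)+(a_i,b_i)\xi^2\in\mathcal R_{j-1}$. Extend the covector $\xi$ by zero on the $A$-orthogonal complement of $\Pi$. Then $A+a_i\xi\otimes\xi>0$. By induction both pairs $(A,W)+(a_i,b_i)\xi^2$ lie in $\mathcal R_j$, so $(A,W)\in\mathcal R_{j+1}$. ∎

From now on $d=n$. Let $\beta_1\le\dots\le\beta_n$ be the eigenvalues of $A^{-1}W$, and put
$$\mathcal Q=\begin{cases}\{(A,W):\beta_1+\dots+\beta_k<0\},&k\le n-2,\\ \{(A,W):\sigma_2(\beta)<0\},&k=n-1.\end{cases}$$
This set is open and invariant under simultaneous congruence of $A$ and $W$.

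**Lemma 4.** $\mathcal Q\subset\mathcal R_\infty$.

*Proof.* Let $\mathcal P=\{\beta_1+\dots+\beta_k<0\}$. In dimension $k$ we have $L_A(W)=\operatorname{tr}(A^{-1}W)$. So the restriction of a pair in $\mathcal P$ to the span of its first $k$ eigenvectors lies in $\mathcal R_0$. Repeated use of Lemma 3 gives $\mathcal P\subset\mathcal R_\infty$. This settles the case $k\le n-2$.

Let $k=n-1$. The set $\mathcal P_\infty=\mathcal P\cup\mathcal P'\cup\mathcal P''\cup\cdots$ is open, invariant under congruence, and contained in $\mathcal R_\infty$. It suffices to show that for each $c>0$ the closed set
$$Z=\{B=B^T:\ \sigma_2(B)=-c,\ (I,B)\notin\mathcal P_\infty\}$$
is empty. Suppose it is not.

On $Z$ we have $\operatorname{tr}B\ge\beta_n$, and hence $\operatorname{tr}B\ge0$. Also $\operatorname{tr}(B^2)=(\operatorname{tr}B)^2+2c$. So the trace attains its minimum on $Z$ at some $B$. This matrix is not scalar, so after a rotation
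$$B=\begin{pmatrix}B_0&v\\v^T&b\end{pmatrix},\qquad v\ne0 .$$
Then $b<\beta_n$, so $T:=\operatorname{tr}B_0>0$. Put $\gamma=b-|v|^2/T$. The matrix $B_0\oplus\gamma$ has the same $\sigma_2$ as $B$ and a smaller trace. Hence $(I,B_0\oplus\gamma)\in\mathcal P_\infty$. By openness, $(I,B_0\oplus(\gamma+\varepsilon))\in\mathcal P_\infty$ for some $\varepsilon>0$.

For $\alpha>0$ put $b_\alpha=b+(\gamma+\varepsilon)(\alpha-1)$ and
$$J_\alpha=\left(I\oplus\alpha,\begin{pmatrix}B_0&v\\v^T&b_\alpha\end{pmatrix}\right),\qquad B_{(\alpha)}=\begin{pmatrix}B_0&v/\sqrt\alpha\\v^T/\sqrt\alpha&b_\alpha/\alpha\end{pmatrix}.$$
The pairs $J_\alpha$ lie on a line with direction $(1,\gamma+\varepsilon)e_n^2$, and $J_\alpha$ is congruent to $(I,B_{(\alpha)})$.

As $\alpha\to\infty$, we have $B_{(\alpha)}\to B_0\oplus(\gamma+\varepsilon)$. So $J_\alpha\in\mathcal P_\infty$ for large $\alpha$.

As $\alpha\to0$, evaluate the quadratic form $(\operatorname{tr}B_{(\alpha)})I-B_{(\alpha)}$ on the vector $(\sqrt\alpha\,v,\ |v|^2/T)$. The value is
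$$|v|^2\big(b_\alpha-|v|^2/T\big)+O(\alpha)=-\varepsilon|v|^2+O(\alpha).$$
So $J_\alpha\in\mathcal P$ for small $\alpha$. It follows that $J_1=(I,B)\in\mathcal P_\infty$, a contradiction. ∎

## 3. Corrugation

All sets of matrix pairs below are $O(n)$-invariant, so it makes sense to say that $J(u,w)$ takes values in them. For a compact set $\mathcal C$, put
$$\mathcal C^\downarrow=\{(A,W-P):(A,W)\in\mathcal C,\ P\ge0\}.$$

**Lemma 5.** *For every compact $\mathcal C\subset\mathcal R_{j+1}$ there is a compact $\widetilde{\mathcal C}\subset\mathcal R_j$ with the following property. Every pair $(u,w)$ with $J(u,w)\in\mathcal C^\downarrow$ on $M$ is a $C^1$ limit of pairs $(\tilde u,\tilde w)$ with $J(\tilde u,\tilde w)\in\widetilde{\mathcal C}^\downarrow$ on $M$ and $\tilde u=u$ near $\partial M$.*

*Proof.* **Step 1: loops.** Let $J\in\mathcal R_{j+1}$. For some unit vector $\xi$, the origin lies in the convex hull of the open set
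$$\Omega=\{(a,b):J+(a,b)\xi^2\in\mathcal R_j\}.$$
This set is path connected. Indeed, one may always decrease $b$. Moreover, over any compact interval of $a$ on which $A+a\xi\otimes\xi>0$, all sufficiently negative $b$ give pairs in $\mathcal R_0$.

Choose a smooth loop in $\Omega$ whose convex hull contains $0$ in its interior. Its averages against smooth positive probability densities form a convex set whose closure contains the loop. So one of these averages is $0$. After reparametrization we have smooth periodic functions $a,b$ of mean zero with
$$J+(a(s),b(s))\xi^2\in\mathcal R_j\quad\text{for all }s.$$

The same $(\xi,a,b)$ works near $J$. Hence finitely many such triples suffice for all $J\in\mathcal C$, and the resulting loops can be kept in one compact set $\mathcal C_1\subset\mathcal R_j$. Choose $\eta>0$ so that the closed $\eta$-neighbourhood $\mathcal C_2$ of $\mathcal C_1$ lies in $\mathcal R_j$. Then choose $\Lambda$ so large that
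$$\mathcal C_3=\{(A,W-\Lambda e\otimes e):(A,W)\in\operatorname{conv}\mathcal C_2,\ |e|=1\}\subset\mathcal R_0 .$$
Set $\widetilde{\mathcal C}=\mathcal C_2\cup\mathcal C_3$. This set does not depend on $(u,w)$.

**Step 2: cells.** Given $(u,w)$, take a finite $\iota$-invariant family of great hyperspheres that includes $\{x_1=0\}$. Call these hyperspheres and $\partial M$ the *walls*. They divide $M$ into open cells, which can be made as small as we wish.

In each cell $D$ pick a point $x_D$, and write $J(u,w)(x_D)=J_D-(0,P_D)$ with $J_D\in\mathcal C$ and $P_D\ge0$. Let $(\xi_D,a_D,b_D)$ be the triple for $J_D$. Regard $\xi_D$ as a tangent vector at $x_D$, and put $\ell_D(x)=\langle x,\xi_D\rangle$. Identify tangent spaces by parallel transport from $x_D$. If the cells are small enough, then on $\overline D$
$$\big|J(u,w)+(0,P_D)+\chi\,(a_D,b_D)(s)\,d\ell_D^2-J_D-\chi\,(a_D,b_D)(s)\,\xi_D^2\big|\le\eta/3\tag{2}$$
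for all $s$ and all $\chi\in[0,1]$.

**Step 3: walls.** Write the walls as $\{d_i=0\}$, where $d_i$ is a unit linear function or $(x_{n+1}-\cos\theta)/\sin\theta$. Then $|\nabla d_i|=1$ on the $i$-th wall.

For $\eta'>0$ choose $\gamma\in C_c^\infty(\mathbb R)$ with $\gamma(-s)=\gamma(s)$, $\gamma''(0)=-\Lambda-1$ and $\gamma''\le\eta'$. The even function $\psi=\rho^2\sum_i\gamma(d_i/\rho)$ tends to $0$ in $C^1$ as $\rho\to0$. Moreover
$$J(u,w+\psi)=J(u,w)+(0,\Psi),\qquad \Psi=\sum_i\gamma''(d_i/\rho)\,\nabla d_i\otimes\nabla d_i+O(\rho).$$
Take $\eta'$ small, and then $\rho$ small. We obtain an open neighbourhood $U$ of the walls such that
$$\Psi\le\tfrac\eta3g\ \text{ on }M,\qquad \Psi\le\tfrac\eta3g-\Lambda e\otimes e\ \text{ on }U,\tag{3}$$
where the unit vector $e$ depends on the point.

**Step 4: oscillation.** For each cell $D\subset\{x_1>0\}$ choose $\chi_D\in C_c^\infty(D;[0,1])$ equal to $1$ on $D\setminus U$. Let $\bar a_D,\bar b_D$ be periodic second primitives of $a_D,b_D$. On $D$ set
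$$\tilde u=u+\varepsilon^2\chi_D\,\bar a_D(\ell_D/\varepsilon),$$
$$\tilde w=w+\psi+\varepsilon^2\chi_D\Big(\bar b_D(\ell_D/\varepsilon)+q\,\frac{w+\psi}{u}\,\bar a_D(\ell_D/\varepsilon)\Big).$$
These extend to smooth even functions on $M$, and $\tilde u=u$ near the walls. On $\overline D$,
$$J(\tilde u,\tilde w)=J(u,w)+(0,\Psi)+\chi_D\,(a_D,b_D)(\ell_D/\varepsilon)\,d\ell_D^2+O(\varepsilon).$$
Take $\varepsilon$ so small that the error is at most $\eta/3$.

Outside $U$ we have $\chi_D=1$, so (2) and (3) give $J(\tilde u,\tilde w)\in\mathcal C_2^\downarrow$. Since $J_D$ is the mean of its loop, $J_D+\chi_D(a_D,b_D)\xi_D^2$ always lies in $\operatorname{conv}\mathcal C_1$. So on $U$, (2) and (3) give $J(\tilde u,\tilde w)\in\mathcal C_3^\downarrow$. Finally, $(\tilde u,\tilde w)$ is arbitrarily $C^1$-close to $(u,w)$ when $\rho$ and then $\varepsilon$ are small. ∎

## 4. From inequalities to exact solutions

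Call a pair $(h,w_0)$ a *seed* if $h\in\mathcal S$, $\mathcal Bw_0=0$, and both $J(h,w_0)$ and $J(h,-w_0)$ take values in $\mathcal Q$.

**Proposition 6.** *If $(h,w_0)$ is a seed, then there are $u,v\in\mathcal S$, arbitrarily $C^0$-close to $h$, with*
$$\mathcal G(u)=\mathcal G(v),\qquad \int_Mu\ne\int_Mv .$$
*If $M=\mathbb S^n$, they can be chosen real-analytic.*

*Proof.* Since $\mathcal Q$ is open, we may add a small multiple of $h$ to $w_0$ and assume $\int w_0\ne0$. The constants below are chosen in the order in which they appear.

**Step 1: barriers.** By Lemma 4 and compactness, $J(h,\pm w_0)$ take values in a compact subset of some $\mathcal R_j$. Apply Lemma 5 to each of these two pairs $j$ times. The approximating pairs have $J\in\mathcal C_0^\downarrow$ for one fixed compact set $\mathcal C_0\subset\mathcal R_0$.

We thus obtain constants $C,\eta>0$ and sequences $(u_m^\pm,w_m^\pm)\to(h,w_0)$ in $C^1$, with $u_m^\pm=h$ near $\partial M$, such that
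$$C^{-1}g\le\tau[u_m^\pm]\le Cg,\qquad \pm\tau[w_m^\pm]\le Cg,\qquad \pm\mathcal L_{u_m^\pm}w_m^\pm\le-2\eta.\tag{4}$$
On a cap we have $\mathcal Bw_m^\pm\to0$, $\mathcal Bx_{n+1}=-1/\sin\theta$ and $\tau[x_{n+1}]=0$. After adding $o(1)x_{n+1}$ to $w_m^\pm$ and decreasing $\eta$, we may therefore also assume $\pm\mathcal Bw_m^\pm\ge0$.

**Step 2: constants independent of $m$.** Let
$$\mathcal U=\{u\in\mathcal S:\ h/3\le u\le3h,\ (3C)^{-1}g\le\tau[u]\le3Cg\}.$$
The operators $\mathcal L_u$, $u\in\mathcal U$, are uniformly elliptic with uniformly bounded coefficients. By (4) there is $C_1$ such that
$$|\mathcal L_uh|\le C_1,\qquad \pm\mathcal L_uw_m^\pm\le C_1\qquad\text{for all }u\in\mathcal U\text{ and all }m .$$
Choose $\delta\in(0,1)$, then $K$, then $\varepsilon\in(0,\delta/8)$, so that
$$C_1\delta\le\frac\eta4,\qquad \delta\int h<\Big|\int w_0\Big|,\qquad \frac{K\delta}4\min h\ge2C_1+\eta,\qquad 2\varepsilon K\max h\le\frac\eta4 .$$

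For $u\in\mathcal U$ we have $(\mathcal L_u-K)h<0$ and $\mathcal Bh=0$. The substitution $z=h\zeta$ therefore turns $(\mathcal L_u-K,\mathcal B)$ into a Neumann problem with negative zeroth-order coefficient. So the comparison principle holds, and the problem is uniquely solvable in Hölder spaces [4, §6.7].

By the Krylov–Safonov estimate, there are $\alpha\in(0,1)$ and $N_0\ge\|w_0\|_{C^\alpha}$ such that, for $u\in\mathcal U$ and $z\in C^2(M)$,
$$\mathcal Bz=0,\quad |z-w_0|\le h,\quad |\mathcal L_uz|\le2K\max h+\eta\quad\Longrightarrow\quad\|z\|_{C^\alpha}\le N_0.\tag{5}$$
Near the boundary, one reflects $z/h$ evenly in Fermi coordinates and applies the interior estimate [4, Cor. 9.24]. No continuity bound on the coefficients is needed.

**Step 3: the switch.** Let $\mathcal K_0$ be the set of even functions $w$ with $|w-w_0|\le\delta h$ and $\|w\|_{C^\alpha}\le N_0$. The functions $f=(w-w_0)/h$, $w\in\mathcal K_0$, are equicontinuous. A fine partition of unity therefore gives a continuous finite-rank linear operator $T:C^0\to C^\infty$, preserving evenness, with $|Tf-f|<\delta/4$ for all these $f$.

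Fix a smooth $\Theta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-\delta/4]$ and to $1$ on $[\delta/4,\infty)$. Define
$$\chi[w]=\Theta\Big(T\frac{w-w_0}h\Big),\qquad u[w]=\chi[w]\,u_m^++(1-\chi[w])\,u_m^- .$$
The functions $\chi[w]$ are bounded in $C^\infty$, independently of $m$. Hence
$$\tau[u[w]]=\chi\,\tau[u_m^+]+(1-\chi)\,\tau[u_m^-]+O(\|u_m^+-u_m^-\|_{C^1}).$$

Fix $m$ so large that $|w_m^\pm-w_0|\le\varepsilon h$ and that every $u[w]$ satisfies the bounds defining $\mathcal U$ with $2$ in place of $3$. Write $w^\pm=w_m^\pm$. We have $u[w]=h$ near $\partial M$. Also $u[w]=u_m^\pm$ near each point where $\pm(w-w_0)\ge\delta h/2$. Therefore
$$u[w]\in\mathcal U,\qquad \pm\mathcal L_{u[w]}w^\pm\le-\eta\quad\text{wherever }\pm(w-w_0)\ge\delta h/2 .\tag{6}$$

The map $w\mapsto u[w]$ is continuous from $(\mathcal K_0,C^0)$ to $C^\infty$ and has bounded range. If $M=\mathbb S^n$, replace $u[w]$ by its projection onto the spherical harmonics up to a fixed large degree. This changes $u[w]$ uniformly little in $C^2$. So (6) persists, and $u[w]$ is now a polynomial.

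**Step 4: the fixed point map.** By the Schauder estimates there is $N_2\ge\|w_0\|_{C^{2,\alpha}}$ such that, for $w\in\mathcal K_0$, the conditions
$$\mathcal Bz=0,\qquad |z-w_0|\le h,\qquad\|(\mathcal L_{u[w]}-K)z\|_{C^\alpha}\le KN_0+\eta$$
imply $\|z\|_{C^{2,\alpha}}\le N_2$. The set
$$\mathcal K=\{w\in\mathcal K_0:\ \mathcal Bw=0,\ \|w\|_{C^{2,\alpha}}\le N_2\}$$
is nonempty, convex and compact in $C^2$.

For $w\in\mathcal K$, $u=u[w]$ and small $t>0$, put
$$E(w)=t^{-1}\big(\mathcal G(u+tw)-\mathcal G(u)\big)-\mathcal L_uw .$$
Taylor's formula gives $\|E(w)\|_{C^\alpha}=O(t)$ uniformly on $\mathcal K$. Fix $t$ so small that $u+tw>0$, $\tau[u+tw]>0$ and $\|E(w)\|_{C^\alpha}\le\eta/4$ for all $w\in\mathcal K$. Let $z=\mathcal T(w)$ be the solution of
$$(\mathcal L_u-K)z=-Kw-E(w),\qquad\mathcal Bz=0 .\tag{7}$$
By uniqueness, $z$ is even.

We claim that $z\in\mathcal K$. Put $\bar z=w^++(\delta-\varepsilon)h$. Then $\mathcal B\bar z\ge0$ and
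$$w_0+(\delta-2\varepsilon)h\le\bar z\le w_0+\delta h,$$
$$(\mathcal L_u-K)(\bar z-z)=\mathcal L_u\bar z+E(w)+K(w-\bar z).$$
We estimate the right side in two cases.

- Where $w-w_0\ge\delta h/2$, (6) bounds it by $-\eta+C_1\delta+\eta/4+2\varepsilon Kh<0$.
- Elsewhere it is at most $2C_1+\eta/4-K\delta h/4<0$.

By comparison, $z\le\bar z\le w_0+\delta h$. The barrier $w^--(\delta-\varepsilon)h$ gives $z\ge w_0-\delta h$ in the same way. Now (5) and the choice of $N_2$ show that $z\in\mathcal K$.

The map $\mathcal T$ is continuous in $C^2$. Indeed, if $w_i\to w$, then every subsequential limit of $\mathcal T(w_i)$ solves (7) for $w$, and so equals $\mathcal T(w)$. By Schauder's fixed point theorem, $\mathcal T(w)=w$ for some $w\in\mathcal K$.

For this $w$, equation (7) says $\mathcal L_uw+E(w)=0$. So $v=u+tw$ satisfies $\mathcal G(v)=\mathcal G(u)$ and $\mathcal Bv=0$. Elliptic regularity gives $v\in\mathcal S$. On $\mathbb S^n$ the function $\mathcal G(u)$ is analytic, so $v$ is analytic [18]. The choice of $\delta$ gives $\int w\ne0$. Finally, $u$ and $v$ are as close to $h$ as we wish when $m$ is large and $t$ is small. ∎

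## 5. Construction of seeds

Put $\lambda=1-q$. The condition $p<p_*$ means that $\lambda>0$ if $k\le n-2$, and that $\lambda>1/2$ if $k=n-1$.

**Lemma 7.** *Let $n\ge3$ and $p<p_*$. There is a function $w\in C^\infty(\mathbb S^n)$, invariant under all coordinate reflections, such that $(1,w)$ is a seed.*

*Proof.* We have $J(1,w)=(g,B)$ with $B=\nabla^2w+\lambda wg$. Write
$$x=(y\cos t,\ z\sin t),\qquad y\in\mathbb S^{n-2},\quad z\in\mathbb S^1,\quad 0\le t\le\pi/2,$$
and take $w=w(t)$. Put $N=n-1$, $\varkappa_1=\cot t$, and $\varkappa_2=\dots=\varkappa_N=-\tan t$. The eigenvalues of $B$ are
$$b_0=w''+\lambda w,\qquad b_i=\varkappa_iw'+\lambda w\quad(1\le i\le N).$$
Sums below run over $1\le i\le N$.

Let $H=\frac1N\sum\varkappa_i$, so that $H'=-1-\frac1N\sum\varkappa_i^2$. Since $n\geq3$, the function $H$ has a unique zero $t_*\in(0,\pi/2)$, given by $\tan^2t_*=1/(n-2)$. At $t_*$,
$$\sum\varkappa_i=0,\qquad\sum\varkappa_i^2=N,\qquad H'=-2.\tag{8}$$

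Put $s=t-t_*$. For small $\varepsilon>0$, choose a smooth function $c(t)$ with values between $\lambda$ and $2$ such that
$$c=2\ \text{ near }s=0,\qquad c=\lambda\ \text{ for }|s|\ge\varepsilon,\qquad|sc'|\le\varepsilon .$$
A slowly varying function of $\log|s|$ has these properties. By (8), $c/H+1/s$ is smooth at $t_*$. Define
$$w(t)=s\,\exp\Big(-\int_{t_*}^t\Big(\frac cH+\frac1s\Big)\Big),\qquad\text{so that}\qquad Hw'+cw=0 .\tag{9}$$
Near each endpoint of $[0,\pi/2]$, the function $1/H$ is smooth and odd about that endpoint. So $w$ is smooth, nonzero and even about each endpoint, and it defines a smooth function on $\mathbb S^n$. Also $w'\ne0$ on $(0,\pi/2)$.

For $|s|\ge\varepsilon$ we have $b_i=\lambda w(1-\varkappa_i/H)$. Hence
$$\sum b_i=0,\qquad (b_1,\dots,b_N)\ne0.\tag{10}$$
This persists at the endpoints, where one of the ratios $\varkappa_i/H$ tends to $0$. For $|s|\le\varepsilon$,
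$$b_i/w'=\varkappa_i-\lambda H/c=\varkappa_i(t_*)+O(\varepsilon).\tag{11}$$
The constants in $O(\varepsilon)$ depend only on $n$ and $\lambda$.

**Case 1: $k\le n-2$.** Here $k<N$. A nonzero vector in $\mathbb R^N$ with zero sum has $k$ entries with negative sum and $k$ entries with positive sum. The same is true of nearby vectors. So (8), (10) and (11) give $(g,\pm B)\in\mathcal Q$ for small $\varepsilon$.

**Case 2: $k=n-1$ and $1/2<\lambda\le2$.** We need
$$\sigma_2(B)=b_0\sum b_i+\tfrac12\Big(\sum b_i\Big)^2-\tfrac12\sum b_i^2<0.\tag{12}$$
For $|s|\ge\varepsilon$ this follows from (10). For $|s|\le\varepsilon$, differentiating (9) gives
$$\frac{Hb_0}{w'}=-H'-c+\frac{c'H}c-\frac{\lambda H^2}c=2-c+O(\varepsilon).$$
Also $\sum b_i=NHw'(1-\lambda/c)$. Together with (8) and (11), this yields
$$\frac{\sigma_2(B)}{N\,w'^2}=(2-c)\Big(1-\frac\lambda c\Big)-\frac12+O(\varepsilon)=-\frac{2(c-1)^2+(2\lambda-1)(2-c)}{2c}+O(\varepsilon).$$
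Since $\lambda>1/2$, the numerator is positive for all $c\in[\lambda,2]$. So (12) holds for small $\varepsilon$.

**Case 3: $k=n-1$ and $\lambda>2$.** This case occurs only for $p<2-n$, and we use a different function. Put $\gamma=\lambda/2>1$. On $s\neq0$, the equation $H\bar w'+\lambda\bar w=0$ has a solution $\bar w=|s|^\gamma e(t)$ with $e$ smooth and positive. It satisfies (10), and hence (12), for $s\ne0$.

Choose a smooth $\zeta$ with $\zeta''>0$ and $\zeta(s)=|s|^\gamma$ for $|s|\ge1$. For small $r>0$ let
$$w=r^\gamma\zeta(s/r)\,e(t)-r^{\gamma-1}.$$
Then
$$\sum b_i=N(Hw'+\lambda w)=-N\lambda r^{\gamma-1}+O(r^\gamma)<0.$$
With $\varrho=\max(|s|,r)$, we also have
$$b_0+\tfrac12\sum b_i\ge c_1\varrho^{\gamma-2}-c_2\varrho^{\gamma-1},$$
where $c_1,c_2>0$ do not depend on $r$. So (12) holds on an interval $|s|\le s_1$ that does not depend on $r$. On $|s|\ge s_1$ we have $w=\bar w-r^{\gamma-1}$, so (12) holds there for small $r$. ∎

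**Lemma 8.** *Let $n\ge3$ and $p<p_*$. Every cap $\mathbb S^n_\theta$, $0<\theta<\pi$, carries a seed.*

*Proof.* Let $w$ be as in Lemma 7. It satisfies the Neumann condition on the equator. Let $\Phi_\theta$ be the conformal dilation of $\mathbb S^n$ that fixes the poles and maps $\mathbb S^n_\theta$ onto the upper hemisphere. The functions
$$h_\theta=1-\cos\theta\,x_{n+1},\qquad w_\theta=h_\theta\cdot(w\circ\Phi_\theta)$$
are even and satisfy $\mathcal Bh_\theta=\mathcal Bw_\theta=0$. They converge smoothly to $(1,w)$ as $\theta\to\pi/2$. Since $\mathcal Q$ is open, they form a seed for all $\theta$ near $\pi/2$, on either side.

Now extend a seed $1$-homogeneously to the cone $\{x_{n+1}\ge\cot\theta\,|x'|\}$. The condition $\mathcal Bf=0$ becomes $\partial_{n+1}f=0$ on the boundary of the cone. The form $\tau[f](x)$ is the Euclidean Hessian of $f$, viewed on $\mathbb R^{n+1}/\mathbb Rx$.

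Compose both functions with $\operatorname{diag}(1,\dots,1,a)$, where $a>0$. This preserves positivity, evenness and the boundary condition, and it changes $J$ by a congruence. It replaces $\cot\theta$ by $a^{-1}\cot\theta$. Every angle is obtained in this way. ∎

**Proof of Theorem 1 and Theorem 2(a).** Apply Proposition 6 to the seeds of Lemmas 7 and 8, and put $\phi=e^{\mathcal G(u)}$. This proves Theorem 2(a). For Theorem 1, take $M=\mathbb S^n$, $h=1$ and $p=1<p_*$. The mean width is a constant multiple of the integral of the support function, so the two mean widths differ. ∎

## 6. Uniqueness

In this section $n\ge2$.

### The range $p\ge k+1$

We recall the standard argument. Order two solutions $h_0,h_1$ so that $c=\max(h_1/h_0)\ge1$. Then
$$\mathcal G(ch_0)=\mathcal G(h_0)+(k+1-p)\log c\le\mathcal G(h_1).$$
The function $ch_0-h_1\ge0$ vanishes somewhere, satisfies the boundary condition, and is a supersolution of a linear elliptic equation. By the strong maximum principle and Hopf's lemma it vanishes identically. If $p>k+1$, this forces $c=1$.

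### The range $k=n-1$, $(n+1)/2\le p<n$

This range corresponds to $1/2\le q<1$.

**Lemma 9.** *In this range, if $h\in\mathcal S$, $\mathcal L_hw=0$ and $\mathcal Bw=0$, then $w=0$.*

*Proof.* Let $(A,W)=J(h,w)$ and $B=A^{-1/2}WA^{-1/2}$. Since $G(A)=\log\det A-\log\operatorname{tr}A$, the equation reads
$$\operatorname{tr}B=\operatorname{tr}(AB)/\operatorname{tr}A.$$
So $\operatorname{tr}B$ is a convex combination of the eigenvalues of $B$. Hence $(\operatorname{tr}B)^2\le\operatorname{tr}(B^2)$, that is,
$$\sigma_2(B)\le0\quad\text{on }M.\tag{13}$$

Let $Q(X,Y)$ be the mixed discriminant of $X,Y,A,\dots,A$, and let $U=(\det A)A^{-1}$. Then
$$Q(A,A)=\det A,\qquad Q(X,A)=\tfrac1nU^{ij}X_{ij},\qquad Q(W,W)=\tbinom n2^{-1}\sigma_2(B)\det A .$$
Write $Q(X,\tau[w])=T^{ij}X_{ij}$. Since $\tau[h]$ and $\tau[w]$ are Codazzi tensors, $U$ and $T$ are divergence-free.

If $\mathcal Bf=0$ and $e$ is tangent to $\partial M$, then
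$$\tau[f](\mu,e)=e(\partial_\mu f)-\cot\theta\,e(f)=0.$$
So $\mu$ is an eigenvector of $U$ and of $T$ along $\partial M$. Also $h\,\partial_\mu w-w\,\partial_\mu h=0$ there. Hence the two integrations by parts below have no boundary terms.

The first is the usual symmetry of mixed volumes:
$$\int hQ(\tau[w],\tau[w])=\int wQ(\tau[w],A).$$
For the second, put $\zeta=w/h$. Multiply the identity
$$hU^{ij}\tau[w]_{ij}=\operatorname{div}(h^2U\nabla\zeta)+nh\zeta\det A$$
by $\zeta/n$ and integrate. This gives
$$\int wQ(\tau[w],A)=\int h\zeta^2\det A-\frac1n\int h^2U(\nabla\zeta,\nabla\zeta).$$

Expanding $W=\tau[w]-q\zeta A$ and using both formulas, we obtain
$$\binom n2^{-1}\int h\,\sigma_2(B)\det A=(1-q)^2\int h\zeta^2\det A+\frac{2q-1}n\int h^2U(\nabla\zeta,\nabla\zeta).$$
The left side is nonpositive by (13). Since $1/2\le q<1$, it follows that $\zeta=0$. ∎

We also need the a priori estimates behind the known existence theorems. For $\mathbb S^n$ they are due to Hu–Ivaki [11]. For caps they are due to Hu–Ivaki [12] and Mei–Wang–Weng [17]; see also [13, §4].

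> Let $1<p<k+1$, and let $M=\mathbb S^n$ or $M=\mathbb S^n_\theta$ with $\theta<\pi/2$. Suppose $\log\phi$ ranges over a $C^\infty$-bounded set of even functions. Then the solutions of (1) are bounded in $C^\infty$, and they satisfy $h\ge c$ and $\tau[h]\ge cg$ for a uniform $c>0$.

**Proof of Theorem 2(b).** Only the range of Lemma 9 remains. Suppose $\mathcal G(h_0)=\mathcal G(h_1)=f$ with $h_0,h_1\in\mathcal S$. For $(t,s)\in[0,1]^2$ put
$$h_t=(1-t)h_0+th_1\in\mathcal S,\qquad f_{t,s}=(1-s)\mathcal G(h_t)+sf .$$
By the quoted estimates, the set
$$X=\{(t,s,h)\in[0,1]^2\times\mathcal S:\ \mathcal G(h)=f_{t,s}\}$$
is compact.

The operator $\mathcal L_h$ maps even $C^{2,\alpha}$ functions with $\mathcal Bw=0$ to even $C^\alpha$ functions. It has index zero, because $\mathcal L_h-K$ is invertible for large $K$. By Lemma 9 it is invertible. By the implicit function theorem, the projection $X\to[0,1]^2$ is a local homeomorphism. Since $X$ is compact, it is a covering map.

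The section $(t,0)\mapsto h_t$ therefore extends continuously over the square. On the other three sides of the square, $f_{t,s}=f$. Solutions of $\mathcal G(h)=f$ are isolated, so the section is constant on the union of these sides. Thus $h_0=h_1$. ∎

## References

1. A. D. Alexandrov, *Uniqueness theorems for surfaces in the large I*, Vestnik Leningrad Univ. 11 (1956).
2. C. Cabezas-Moreno, *On a question by Firey concerning uniqueness*, arXiv:2609.10238.
3. S.-S. Chern, *Integral formulas for hypersurfaces in Euclidean space and their applications to uniqueness theorems*, J. Math. Mech. 8 (1959), 947–955.
4. D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.
5. M. Gromov, *Partial Differential Relations*, Springer, 1986.
6. B. Guan, P. Guan, *Convex hypersurfaces of prescribed curvatures*, Ann. of Math. 156 (2002), 655–673.
7. P. Guan, C. Ren, Z. Wang, *Global $C^2$ estimates for convex solutions of curvature equations*, Comm. Pure Appl. Math. 68 (2015).
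8. P. Guan, Z. Wang, X. Zhang, *A proof of Alexandrov's uniqueness theorem for convex surfaces in $\mathbb R^3$*, Ann. Inst. H. Poincaré Anal. Non Linéaire 33 (2016), 329–336.
9. P. Guan, C. Xia, *$L^p$ Christoffel–Minkowski problem: the case $1<p<k+1$*, arXiv:1709.00745.
10. Q. Han, N. Nadirashvili, Y. Yuan, *Linearity of homogeneous order-one solutions to elliptic equations in dimension three*, Comm. Pure Appl. Math. 56 (2003).
11. Y. Hu, M. N. Ivaki, *Prescribed $L_p$ curvature problem*, arXiv:2312.02122.
12. Y. Hu, M. N. Ivaki, *Capillary $L_p$-curvature problem*, arXiv:2602.21832.
13. J. Hu, Y. Hu, B. Yang, *Capillary John ellipsoid theorem with applications to capillary curvature problems*, arXiv:2603.27252.
14. H. B. Lawson, R. Osserman, *Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system*, Acta Math. 139 (1977).
15. T. Lee, *An eigenvalue problem for prescribed curvature equations*, arXiv:2304.07614.
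16. X. Mei, G. Wang, L. Weng, *Prescribed $L_p$ quotient curvature problem and related eigenvalue problem*, arXiv:2402.12314.
17. X. Mei, G. Wang, L. Weng, *Prescribed $L_p$ curvature problem for convex capillary hypersurface*, arXiv:2512.16686.
18. C. B. Morrey, *On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I*, Amer. J. Math. 80 (1958).
19. S. Müller, V. Šverák, *Convex integration for Lipschitz mappings and counterexamples to regularity*, Ann. of Math. 157 (2003).
20. R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.
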